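\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathcal N}
\newcommand{\br}{\langle\rho\rangle}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Solvability of Toda systems with large masses on an arbitrary closed surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Toda system of any simple Lie algebra, on any closed surface and with any fixed smooth positive weights, is solvable for all masses outside a set of density zero. In a unit cube of masses whose coordinates are at least $r$, the exceptional set has measure $O(r^{-K})$ for every $K$, whatever the ratios between the masses. On the round sphere the system is solvable on the whole closure of almost every chamber. The main new case is the sphere, where the known min-max schemes do not reach large masses and the degree of the $SU(3)$ system vanishes. We do not obtain every non-critical mass.
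\end{abstract}

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian surface of area one, with Laplace--Beltrami operator $\Delta$. We study the Toda system in mean field form,
\begin{equation}\label{toda}
\Delta u_i+\sum_{j=1}^n a_{ij}\rho_j\Big(\frac{h_je^{u_j}}{\int_M h_je^{u_j}}-1\Big)=0,\qquad 1\le i\le n .
\end{equation}
The $h_i$ are smooth positive weights, the $\rho_i>0$ are the masses, and $A=(a_{ij})$ is the Cartan matrix of a simple Lie algebra. For $SU(n+1)$ one has $a_{ii}=2$, $a_{i,i\pm1}=-1$, and the other entries vanish. Solutions that differ by constants are identified.

For $n=1$, (\ref{toda}) is the mean field equation, which contains the Nirenberg problem. For $n\ge2$ it arises from the Pl\"ucker formulae for holomorphic curves and as a limit of non-abelian Chern--Simons vortex equations; see \cite{dunne,lwy}.

The basic question is for which $\rho=(\rho_1,\dots,\rho_n)$ a solution exists. Call $\rho$ \emph{critical} if some $\rho_i$ lies in $4\pi\mathbb N$, and call the components of the non-critical set \emph{chambers}. For $n=1$, Djadli \cite{djadli} proved existence for every non-critical mass on Riemann surfaces of every genus, and Chen--Lin \cite{cl} computed the degree. The blow-up analysis of systems has been developed largely in order to extend these results. It includes the work of Jost--Lin--Wang \cite{jlw}, the classification theorem of Lin--Wei--Ye \cite{lwy}, the profile of fully bubbling solutions found by Lin--Wei--Zhang \cite{lwz}, and the a priori bounds of \cite{lwyz,lyz}. In positive genus, existence for all non-critical masses was proved by Battaglia--Jevnikar--Malchiodi--Ruiz \cite{bjmr} for $SU(3)$, and by Battaglia \cite{bat} for $B_2$ and $G_2$.

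Much less is known on the sphere. The scheme of \cite{bjmr} keeps the components apart on disjoint non-contractible curves, and there are no such curves on $\mathbb S^2$ or $\mathbb{RP}^2$. The min-max results for $SU(3)$ that include the sphere \cite{mn,mr,jkm} require one of the masses to be below $8\pi$. Recently Lee--Li--Wei--Yang--Zhang \cite{llwyz} computed the Leray--Schauder degree $d_{m,k}$ of the $SU(3)$ system in the chamber $(4\pi m,4\pi(m+1))\times(4\pi k,4\pi(k+1))$ on an oriented surface:
\begin{equation}\label{degree}
\sum_{m,k\ge0}d_{m,k}x^my^k=(1-x)^{\chi(M)-1}(1-y)^{\chi(M)-1}(1-xy)^{\chi(M)}.
\end{equation}
On the sphere this is a polynomial, so the degree vanishes as soon as one mass exceeds $16\pi$. We know of no published existence theorem on the sphere for general weights and arbitrarily large values of all the masses, even for $SU(3)$. This article gives such a theorem in every rank.

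Our assumptions are:
\begin{eqnarray*}
(H):&(i)& h_i\in C^\infty(M)\ \mbox{ and }\ h_i>0,\quad i=1,\dots,n;\\
&(ii)& A=SD,\ \mbox{ with $S$ symmetric positive definite}\\
&&\mbox{and $D$ diagonal with positive entries.}
\end{eqnarray*}
The Cartan matrix of every simple Lie algebra satisfies $(ii)$. No sign condition is imposed on the $a_{ij}$, and $M$ need not be orientable.

\begin{defin}
A solution of (\ref{toda}) is \emph{non-degenerate} if the only solutions of the linearized system are constants.
\end{defin}

\begin{thm}\label{thm-main}
Let $(H)$ hold. For every $K\ge1$ there are constants $C$ and $R$ with the following property. Each cube $Q=\prod_i[r_i,r_i+1]$ with $r:=\min_ir_i\ge R$ contains a closed set $Z$ with
\begin{equation}\label{measure}
|Z|\le Cr^{-K},
\end{equation}
such that for all $\rho\in Q\setminus Z$ the system (\ref{toda}) has a non-degenerate solution. This solution satisfies
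\begin{equation}\label{uniform}
\Big\|\log\frac{h_ie^{u_i}}{\int_Mh_ie^{u_i}}\Big\|_{C^2(M)}\le\frac Cr,\qquad i=1,\dots,n.
\end{equation}
\end{thm}

The constants do not depend on $\max_ir_i$. So the theorem applies to every chamber far from the coordinate hyperplanes.

\begin{cor}\label{cor1}
Let $(H)$ hold.
\begin{enumerate}
\item[(a)] The masses in $(0,X]^n$ for which (\ref{toda}) has no solution form a set of outer measure $O(X^{n-1})$ as $X\to\infty$. In each cone $\{\min_i\rho_i\ge\theta|\rho|\}$, $\theta>0$, they form a set of finite outer measure.
\item[(b)] If $M$ is diffeomorphic to $\mathbb S^2$, the $SU(3)$ system has at least two solutions for every non-critical $\rho\in Q\setminus Z$, provided $r$ is large.
\end{enumerate}
\end{cor}

There is also an explicit sufficient condition. The eigenvalues $\nu_1(\rho)\le\dots\le\nu_n(\rho)$ of $A\diag(\rho)$ are real and positive.

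\begin{thm}\label{thm-gap}
Let $(H)$ hold. There is $R$ such that (\ref{toda}) has a non-degenerate solution whenever
$$\min_i\rho_i\ge R\qquad\mbox{and}\qquad\dist\big(\nu_s(\rho),\Spec(-\Delta)\big)\ge R,\quad s=1,\dots,n.$$
\end{thm}

\begin{cor}\label{cor2}
Let $(H)$ hold on the round sphere or the round projective plane. Among the $X^n$ closed chambers $\prod_i[4\pi m_i,4\pi(m_i+1)]$, $0\le m_i<X$, all but $O(X^{n-1/2})$ consist entirely of masses for which (\ref{toda}) is solvable. This includes the critical masses on their boundaries.
\end{cor}

\begin{rem}
These results fall short of a full extension of Djadli's theorem. The constants depend on $g$ and on the weights, and we do not show that the system is solvable on $Z$. Singular sources are not treated. The question whether (\ref{toda}) is solvable on the sphere in every rank, for all weights and all non-critical masses, is not settled here.
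\end{rem}

The solutions in \cite{lwz} concentrate at a point. Ours are at the opposite extreme: by (\ref{uniform}) their densities are almost constant. For this reason neither the topology of $M$ nor any a priori bound enters the construction. The difficulty is instead that the linearized system is a Helmholtz system at high frequency, and it fails to be invertible on many hypersurfaces of masses. We approximate the solution to high order and discard the masses at which an eigenvalue is very close to zero. This idea comes from the study of resonant singular perturbation problems, in particular Malchiodi--Montenegro \cite{mm}; see also del Pino--Kowalczyk--Wei \cite{dkw}.

For a system this idea is not enough. The error of the expansion is a power of $1/\min_i\rho_i$, while the small divisors are powers of $1/\max_i\rho_i$, and the two may be unrelated. We therefore argue by induction on the rank. As some masses tend to infinity, their components drop out, and the others solve a smaller system whose matrix is a Schur complement of $A$. We solve the smaller system exactly and expand around its solution. Schur complements of Cartan matrices need not be Cartan matrices, which is why $(H)$ is stated in this generality.

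The article is organized as follows. Section two contains the facts on the linearized system and the approximate solutions. The theorems and corollaries are proved in section three. The estimate for the measure of the resonant masses is proved separately in section four.

\section{Some facts on the linearized system}

Replacing $\rho$ by $D\rho$ replaces $A$ by $S$. This does not change the $\nu_s$, and the image of a unit cube is covered by a bounded number of unit cubes. So we may assume that $A$ is symmetric. Functions of vectors are taken componentwise. Put
$$B=A^{-1},\qquad P=\diag(\rho),\qquad f=B\Delta\log h,$$
and consider the equation
\begin{equation}\label{eqv}
\N_\rho(v):=B\Delta v+P(e^v-1)-f=0 .
\end{equation}
If $v$ solves (\ref{eqv}), integration gives $\int_Me^{v_i}=1$. Hence $u=v-\log h$ solves (\ref{toda}), and the function inside the norm in (\ref{uniform}) is $v_i$. The linearization of (\ref{eqv}) is
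$$L_v=B\Delta+\diag(\rho_ie^{v_i}),$$
a self-adjoint operator on $L^2(M,\R^n)$ with domain $H^2$ and compact resolvent. If $\phi$ solves the linearization of (\ref{toda}) at $u$, then $(\phi_i-\int_Me^{v_i}\phi_i)_i$ lies in the kernel of $L_v$. Thus $u$ is non-degenerate whenever $L_v$ is invertible.

From now on we study (\ref{eqv}) for an arbitrary symmetric positive definite $B$ and an arbitrary $f\in C^\infty(M,\R^n)$. We write $\br=2+|\rho|$. The symbol $\|\cdot\|$ denotes the $L^2$ norm or the operator norm on $L^2$. Constants may depend on $M$, $B$, $f$ and on the indicated exponents, but never on $\rho$. We use the embeddings $H^2\subset C^0$ and $H^4\subset C^2$, the fact that $H^s$ is an algebra for $s\ge2$, and the estimate
$$\|\phi\|_{H^{s+2}}\le C(\|\Delta\phi\|_{H^s}+\|\phi\|).$$

\begin{lem}\label{lem-reg}
Let $\tau\ge0$, and let $v$ be a smooth solution of (\ref{eqv}) with $\|v\|_\infty\le1$ and $\|L_v^{-1}\|\le\br^\tau$. For each integer $s\ge0$ there are $C$ and $p$, depending on $s$ and $\tau$, such that
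\begin{equation}\label{reg}
\|v\|_{H^s}+\|e^v\|_{H^s}\le C\br^p,\qquad\|L_v^{-1}\psi\|_{H^{s+2}}\le C\br^p\|\psi\|_{H^s}.
\end{equation}
Moreover
\begin{equation}\label{dual}
\|L_v^{-1}\Delta\psi\|\le C\br^{\tau+1}\|\psi\|,\qquad\psi\in H^2 .
\end{equation}
\end{lem}

\noindent{\bf Proof of Lemma \ref{lem-reg}:} Since $\|v\|_\infty\le1$, Moser's inequality gives $\|e^v\|_{H^s}\le C(1+\|v\|_{H^s})$. The first bound in (\ref{reg}) follows by induction on $s$ from $B\Delta v=f-P(e^v-1)$.

Let $\phi=L_v^{-1}\psi$, so that $B\Delta\phi=\psi-Pe^v\phi$. This gives
$$\|\phi\|_{H^2}\le C\br^{\tau+1}\|\psi\|,$$
and the second bound in (\ref{reg}) follows by induction on $s$. In particular $\|\Delta L_v^{-1}\|\le C\br^{\tau+1}$. Taking adjoints gives (\ref{dual}). $\Box$

\begin{lem}\label{lem-fix}
There is $C_1$ with the following property. Let $v^a$ be smooth, let $\Lambda\ge1$, and put $\eta=\|\N_\rho(v^a)\|_{H^2}$. Suppose that
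$$\|v^a\|_{C^2}\le1,\qquad\|L_{v^a}^{-1}\|\le\Lambda,\qquad C_1\br^3\Lambda^2\eta\le1 .$$
Then (\ref{eqv}) has a smooth solution $v$ with
$$\|v-v^a\|_{C^2}\le C\br^2\Lambda\eta,\qquad\|L_v^{-1}\|\le2\Lambda .$$
\end{lem}

\noindent{\bf Proof of Lemma \ref{lem-fix}:} As in the previous proof, $L_{v^a}^{-1}$ maps $L^2$ to $H^2$ with norm at most $C_2\br\Lambda$. The function $v=v^a+\phi$ solves (\ref{eqv}) if and only if $\phi$ is a fixed point of
$$\phi\mapsto-L_{v^a}^{-1}\big[\N_\rho(v^a)+Pe^{v^a}(e^\phi-1-\phi)\big].$$
Let $b=2C_2\br\Lambda\eta$. If $C_1$ is large, then $b\le1$, and on the ball of radius $b$ in $H^2$ this map has Lipschitz constant at most $C\br^2\Lambda b\le\frac12$. It sends $0$ to a point of norm at most $b/2$. So it has a fixed point with $\|\phi\|_{H^2}\le b$, which is smooth by elliptic regularity.

From $B\Delta\phi=-\N_\rho(v^a)-Pe^{v^a}(e^\phi-1)$ we get
$$\|\phi\|_{H^4}\le C(\eta+\br b)\le C\br^2\Lambda\eta .$$
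Finally $\|L_v-L_{v^a}\|\le C\br b\le\frac1{2\Lambda}$ if $C_1$ is large, which gives the bound on $L_v^{-1}$. $\Box$

\medskip

Next we split the components into a light group and a heavy group. Fix $0\le k<n$. According to $\R^n=\R^k\times\R^{n-k}$, write
$$\rho=(\rho',\rho''),\quad v=(v',v''),\quad f=(f',f''),\quad B=\begin{pmatrix}B'&E\\E^{t}&B''\end{pmatrix},$$
and set
$$P'=\diag(\rho'),\qquad T=2+|\rho'|,\qquad m=\min_{j>k}\rho_j,\qquad\partial=\sum_{j>k}\frac{\partial}{\partial\rho_j}.$$
The \emph{reduced system} is
\begin{equation}\label{reduced}
B'\Delta w+P'(e^w-1)=f' .
\end{equation}
It has the form (\ref{eqv}) in rank $k$, and $(B')^{-1}$ is a Schur complement of $B^{-1}$. We denote its linearization at $w$ by $L'_w$. If $k=0$, then $T=2$ and all statements about $w$ are void.

\begin{lem}\label{lem-app}
Let $\tau\ge0$ and $N\in\mathbb N$. There are $C$ and $p\ge1$, depending on $\tau$ and $N$, with the following property. Let $w$ be a smooth solution of (\ref{reduced}) with $\|w\|_\infty\le1$ and $\|(L_w')^{-1}\|\le T^\tau$. For all $\rho''$ with $m\ge CT^p$ there is a smooth function $v^a$, depending real analytically on $\rho''$ as an element of $H^4$, such that
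\begin{eqnarray}
\|v^a-(w,0)\|_{C^2}&\le&CT^pm^{-1},\label{app1}\\
\|\N_\rho(v^a)\|_{H^2}&\le&CT^pm^{-N},\label{app2}\\
\|\partial V-\Pi\|_\infty&\le&CT^pm^{-2}.\label{app3}
\end{eqnarray}
Here $V=\diag(\rho_ie^{v_i^a})$, and $\Pi$ is the projection onto the last $n-k$ coordinates.
\end{lem}

\noindent{\bf Proof of Lemma \ref{lem-app}:} Let $\epsilon=(1/\rho_j)_{j>k}$, and look for $v^a$ in the form
$$v^a=\big(w+\phi,\ \log(1+\epsilon z)\big).$$
Then $\N_\rho(v^a)=(F_1,F_2)$, where
\begin{eqnarray*}
F_1&=&L'_w\phi+P'e^w(e^\phi-1-\phi)+E\Delta\log(1+\epsilon z),\\
F_2&=&z-f''+E^t\Delta(w+\phi)+B''\Delta\log(1+\epsilon z).
\end{eqnarray*}
We first solve $F_1=F_2=0$ by formal series
$$\phi=\sum_{|\alpha|\ge1}\epsilon^\alpha\phi_\alpha,\qquad z=\sum_{|\alpha|\ge0}\epsilon^\alpha z_\alpha,\qquad z_0=f''-E^t\Delta w .$$
The coefficients of $\epsilon^\alpha$ in $e^\phi-1-\phi$ and in $\log(1+\epsilon z)$ are polynomials in the $\phi_\beta$ and $z_\beta$ with $|\beta|<|\alpha|$. So $F_1=0$ determines $\phi_\alpha$, and then $F_2=0$ determines $z_\alpha$. Each coefficient is obtained from $w$ and $f$ by finitely many linear combinations, products, multiplications by $P'e^w$, and applications of $\Delta$ and $(L'_w)^{-1}$. By Lemma \ref{lem-reg}, applied to (\ref{reduced}), each of its Sobolev norms is at most a constant times a power of $T$. The constant and the power depend only on $\alpha$, $\tau$ and the order of the norm.

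Now truncate both series at $|\alpha|\le N$, and let $\epsilon$ be complex. Choose $\vartheta=cT^{-p_0}$, with $c$ small and $p_0$ large. Then, on the polydisc $\max_j|\epsilon_j|\le\vartheta$, we have $\|\phi\|_{H^4}\le1$, and the series for $\log(1+\epsilon z)$ converges in $H^4$ to a function of norm at most $1$. On this polydisc
$$\phi,\quad z,\quad\log(1+\epsilon z),\quad P'e^{w+\phi}\in H^4\qquad\mbox{and}\qquad F_1,\ F_2\in H^2$$
are holomorphic in $\epsilon$ and bounded by $CT^{p_1}$, for some $p_1$.

The functions $\phi$ and $\log(1+\epsilon z)$ vanish at $\epsilon=0$. All Taylor coefficients of $F_1$ and $F_2$ of order at most $N$ vanish. For $\max_j\epsilon_j=1/m\le\vartheta/2$, the Schwarz lemma on the complex line through $\epsilon$ therefore gives (\ref{app1}) and (\ref{app2}) with a suitable $p$.

The diagonal entries of $V$ are $\rho_ie^{w_i+\phi_i}$ for $i\le k$ and $\rho_j+z_j$ for $j>k$. On functions of $\epsilon$ we have $\partial=-\sum_j\epsilon_j^2\,\partial/\partial\epsilon_j$. So (\ref{app3}) follows from Cauchy's estimate, after increasing $p$. $\Box$

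\section{The proofs of Theorems \ref{thm-main} and \ref{thm-gap}}

Call $\rho$ \emph{$(\tau,C_0)$-admissible} if (\ref{eqv}) has a smooth solution $v$ with
$$\|v\|_{C^2}<\frac{C_0}{\min_i\rho_i},\qquad\|L_v^{-1}\|<\br^\tau .$$
The admissible set is open, by the implicit function theorem applied to $\N_\rho:H^4\to H^2$. By the discussion following (\ref{eqv}), Theorem \ref{thm-main} is a consequence of the next proposition.

\begin{prop}\label{prop1}
Let $K\ge1$ and $\tau=K+3$. There are $C_0$, $C$ and $R$ such that, in each cube $Q=\prod_i[r_i,r_i+1]$ with $r=\min_ir_i\ge R$, the masses that are not $(\tau,C_0)$-admissible have measure at most $Cr^{-K}$.
\end{prop}

\noindent{\bf Proof of Proposition \ref{prop1}:} We argue by induction on $n$, assuming the statement in all ranks $1\le k<n$ and for all data. There are finitely many orderings of the components, so we may assume that
$$r=r_1\le r_2\le\dots\le r_n .$$

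\medskip
\noindent{\bf Step one: the choice of the heavy group.} Put $\Gamma_1=1$. For $l=1,\dots,n$ define successively
$$N_l=\lceil(2K+7)\Gamma_l\rceil+2,\qquad q_l=2p_l+2\tau+3,\qquad\Gamma_{l+1}=q_l\Gamma_l .$$
Here $p_l$ is the exponent given by Lemma \ref{lem-app} for $N=N_l$ and $k=n-l$. None of these numbers depends on $Q$.

Let $l$ be the smallest index in $\{1,\dots,n-1\}$ with $r_{n-l}^{\,q_l}\le r_{n-l+1}$, and let $l=n$ if there is no such index. Put $k=n-l$, and write $\Gamma,N,p$ for $\Gamma_l,N_l,p_l$. By the minimality of $l$ we have $r_n\le r_{k+1}^{\,\Gamma}$. Hence, for all $\rho\in Q$,
\begin{equation}\label{scales}
r_n\le m^{\Gamma},\qquad\br\le Cr_n,\qquad T^{2p+2\tau+2}\le C\,\frac mr .
\end{equation}
For $k\ge1$ the last inequality follows from $T\le Cr_k$ and $r_k^{\,q_l-1}\le r_{k+1}/r_k$. For $k=0$ it follows from $T=2$ and $m\ge r$.

\medskip
\noindent{\bf Step two: the approximate solution.} Write $Q=Q'\times Q''$. By the induction hypothesis, the points of $Q'$ that are not admissible for the reduced system (\ref{reduced}) have measure at most $Cr^{-K}$. Fix an admissible $\rho'\in Q'$ and a corresponding solution $w$. Then
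$$\|w\|_{C^2}\le C/r,\qquad\|(L'_w)^{-1}\|\le T^\tau .$$
If $k=0$ there is nothing to fix. By (\ref{scales}), Lemma \ref{lem-app} applies on a neighborhood of $Q''$ when $r$ is large. It gives
\begin{equation}\label{va}
\|v^a\|_{C^2}\le\frac Cr,\qquad\eta:=\|\N_\rho(v^a)\|_{H^2}\le Cm^{1-N}.
\end{equation}

\medskip
\noindent{\bf Step three: the removal of resonances.} In section four we show that, for $r$ large and $0<\delta\le T^{-\tau}/4$,
\begin{equation}\label{wegner}
\big|\{\rho''\in Q'':\ \dist(0,\Spec L_{v^a})\le\delta\}\big|\le Cr_nT^{2\tau+2}\delta .
\end{equation}
By (\ref{scales}), $T^{2\tau+2}\le r_n$ for $r$ large. So we may take $\delta=r_n^{-K-2}$. Outside a subset of $Q''$ of measure at most $Cr_n^{-K}\le Cr^{-K}$, we then have
\begin{equation}\label{resolvent}
\|L_{v^a}^{-1}\|\le\Lambda:=r_n^{K+2}.
\end{equation}

\medskip
\noindent{\bf Step four: the exact solution.} Suppose that (\ref{resolvent}) holds. By (\ref{scales}), (\ref{va}) and the choice of $N$,
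$$\br^3\Lambda^2\eta\le Cr_n^{2K+7}m^{1-N}\le Cm^{(2K+7)\Gamma+1-N}\le\frac Cm\le\frac Cr .$$
For $r$ large, Lemma \ref{lem-fix} gives a solution $v$ of (\ref{eqv}) with
$$\|v\|_{C^2}\le\frac Cr,\qquad\|L_v^{-1}\|\le2r_n^{K+2}<\br^\tau .$$
Since $\min_i\rho_i\le2r$, the point $\rho$ is $(\tau,C_0)$-admissible, with $C_0$ independent of $Q$ and $\rho$.

The non-admissible set is closed in $Q$. By Steps two and three and Fubini's theorem, its measure is at most $Cr^{-K}$. Proposition \ref{prop1} and Theorem \ref{thm-main} are proved. $\Box$

\medskip

Let $|B^{-1}|$ be the operator norm of the matrix $B^{-1}$, and let $\|f\|_\infty=\max_i\sup_M|f_i|$. The $\nu_s(\rho)$ are the eigenvalues of $B^{-1}P$. Theorem \ref{thm-gap} follows from the next proposition with $\sigma=1$.

\begin{prop}\label{prop2}
For every $\sigma>0$ there are $C_0$ and $R$ such that $\rho$ is $(4,C_0)$-admissible whenever $\min_i\rho_i\ge R$ and
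$$d:=\min_s\dist\big(\nu_s(\rho),\Spec(-\Delta)\big)\ge|B^{-1}|\,\|f\|_\infty+\sigma .$$
\end{prop}

\noindent{\bf Proof of Proposition \ref{prop2}:} We again use induction on $n$. Order the masses increasingly, and apply Step one with $K=1$, $\tau=4$ and $r_i=\rho_i$.

We first check that the reduced system satisfies the hypothesis with $\sigma/2$ in place of $\sigma$. The numbers $1/\nu_s$ are the eigenvalues of $P^{-1/2}BP^{-1/2}$. This matrix differs from
$$\begin{pmatrix}(P')^{-1/2}B'(P')^{-1/2}&0\\0&0\end{pmatrix}$$
by at most $Cm^{-1/2}$. By Weyl's inequality, each eigenvalue $\nu'$ of $(B')^{-1}P'$ satisfies $|1/\nu'-1/\nu_s|\le Cm^{-1/2}$ for some $s$. Since $\nu'\le CT$, (\ref{scales}) gives, for $r$ large,
$$|\nu'-\nu_s|\le CT^2m^{-1/2}\le Cr^{-1/2}.$$
Also $|(B')^{-1}|\le|B^{-1}|$ and $\|f'\|_\infty\le\|f\|_\infty$. So the induction hypothesis shows that $\rho'$ is admissible, and Step two gives $v^a$ satisfying (\ref{va}).

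On the $\lambda$-eigenspace of $-\Delta$, the operator $B\Delta+P$ acts as the matrix
$$P-\lambda B=B^{1/2}\big(B^{-1/2}PB^{-1/2}-\lambda\big)B^{1/2}.$$
Hence $\|(B\Delta+P)\phi\|\ge d\,|B^{-1}|^{-1}\|\phi\|$. The difference $L_{v^a}-(B\Delta+P)$ is a diagonal matrix whose entries are those of
$$P(e^{v^a}-1)=f-B\Delta v^a+\N_\rho(v^a).$$
By (\ref{va}) its norm is at most $\|f\|_\infty+C/r$. For $r$ large we obtain $\|L_{v^a}^{-1}\|\le2|B^{-1}|/\sigma$. So (\ref{resolvent}) holds, and Step four completes the proof. $\Box$

\medskip

\noindent{\bf Proof of Corollary \ref{cor1}:} Consider unit cubes with integer corners. Among those meeting $(0,X]^n$, at most $CX^{n-1}$ have a given value of $r$. Summing (\ref{measure}) with $K=2$ gives the first statement of (a). Among the cubes meeting the cone, at most $C(1+r)^{n-1}$ have a given value of $r$. Taking $K=n+1$ gives the second statement.

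For (b), the total degree is zero by (\ref{degree}), while a non-degenerate solution has local degree $\pm1$. So there is another solution. $\Box$

\medskip

\noindent{\bf Proof of Corollary \ref{cor2}:} The $\nu_s$ are the ordered eigenvalues of $A^{1/2}PA^{1/2}$. They are therefore Lipschitz in $\rho$, and along the direction $(1,\dots,1)$ they increase at a rate bounded below by a positive constant. On the round sphere and the round projective plane, $-\Delta$ has $O(X^{1/2})$ distinct eigenvalues below $CX$. Hence, for each fixed $R'$, the masses with $|\rho|\le CX$ and
$$\min_i\rho_i\le R'\qquad\mbox{or}\qquad\min_s\dist(\nu_s,\Spec(-\Delta))\le R'$$
have measure $O(X^{n-1/2})$. If $R'$ is large, this set contains every chamber whose closure has a point violating the hypotheses of Theorem \ref{thm-gap}. So there are $O(X^{n-1/2})$ such chambers. $\Box$

\section{The determination of the non-resonant masses}

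It remains to prove (\ref{wegner}). We keep the setting of Step two. Thus $\rho'$ and $w$ are fixed, (\ref{scales}) holds, $r$ is large, and
$$L_{v^a}=B\Delta+V,\qquad0\le V\le Cr_n .$$
We can vary only the heavy masses. So we must first show that an eigenfunction with a small eigenvalue is not carried almost entirely by the light components.

\begin{lem}\label{lem-speed}
There is $c>0$ with the following property. If $L_{v^a}\phi=\mu\phi$, $\|\phi\|=1$ and $|\mu|\le T^{-\tau}/4$, then
$$\int_M\big((\partial V)\phi\big)\cdot\phi\ \ge\ c\,T^{-2\tau-2}.$$
\end{lem}

\noindent{\bf Proof of Lemma \ref{lem-speed}:} Write $\phi=(\phi',\phi'')$. The first $k$ equations read
$$L'_w\phi'=-E\Delta\phi''+(\mu-W)\phi',\qquad W=\diag\big(\rho_i(e^{v_i^a}-e^{w_i})\big)_{i\le k}.$$
By (\ref{app1}), $\|W\|_\infty\le CT^{p+1}/m$. Apply $(L'_w)^{-1}$ and use (\ref{dual}) for the reduced system. This gives
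$$\|\phi'\|\le CT^{\tau+1}\|\phi''\|+\Big(\frac14+\frac{CT^{p+\tau+1}}m\Big)\|\phi'\| .$$
By (\ref{scales}) the last bracket is at most $\frac12$. Hence $\|\phi'\|\le CT^{\tau+1}\|\phi''\|$, and therefore
$$\|\phi''\|^2\ge2c\,T^{-2\tau-2}$$
for some $c>0$. This is trivially true when $k=0$. By (\ref{app3}) and (\ref{scales}),
$$\int_M\big((\partial V)\phi\big)\cdot\phi\ge\|\phi''\|^2-CT^pm^{-2}\ge c\,T^{-2\tau-2}.\qquad\Box$$

\medskip

\noindent{\bf Proof of (\ref{wegner}):} Consider a line $t\mapsto\rho''_0+t(1,\dots,1)$. It meets $Q''$ for $t$ in an interval $I$ of length at most $1$. Along it, $L_{v^a}$ is a self-adjoint analytic family with fixed domain and compact resolvent. By the theorem of Rellich and Kato \cite[Theorem VII.3.9]{kato}, its eigenvalues can be labelled as analytic functions $\mu_j(t)$, with an orthonormal basis of analytic eigenfunctions $\phi_j(t)$. They satisfy
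$$\mu_j'(t)=\int_M\big((\partial V)\phi_j\big)\cdot\phi_j .$$

We first count the relevant branches. By (\ref{app3}) and (\ref{scales}), $|\mu_j'|\le2$. So a branch that enters $[-\delta,\delta]$ somewhere on $I$ satisfies $\mu_j\ge-3$ on all of $I$. Since $B$ is positive definite,
$$\int_M(L_{v^a}\phi)\cdot\phi\le-c\|\nabla\phi\|^2+Cr_n\|\phi\|^2 .$$
By the min-max principle and Weyl's law for $-\Delta$, there are at most $Cr_n$ such branches.

By Lemma \ref{lem-speed}, $\mu_j'\ge cT^{-2\tau-2}$ whenever $|\mu_j|\le\delta$. So for each $j$ the set $\{t\in I:|\mu_j(t)|\le\delta\}$ is an interval of length at most $2c^{-1}T^{2\tau+2}\delta$. The resonant part of $I$ therefore has length at most $Cr_nT^{2\tau+2}\delta$. The set in (\ref{wegner}) is closed, and integrating over all lines parallel to $(1,\dots,1)$ proves (\ref{wegner}). $\Box$

\end{document}
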